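# Polynomial Castelnuovo–de Franchis inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** A surface with no pencil of genus at least 2 satisfies the Castelnuovo–de Franchis inequality $p_g\ge 2q-3$. We prove that in fact $p_g>q^2/4$ when $q\geq 3$. More generally, we attach to every irregular compact Kähler manifold numbers $g_1\ge\dots\ge g_a\ge1$ with sum $q$. We show that each Hodge component of the cup product $\bigwedge^kH^1\to H^k$ has rank at least the $k$-th elementary symmetric function of the $g_i$. For $n$-folds without Albanese fibrations this replaces the known linear bounds by bounds of the optimal order $q^k$, and for large $q$ we obtain $\chi(\omega_X)\ge(q/n-1)^n$. As an application, the first Betti numbers of finite-index normal subgroups of a Kähler group either grow linearly along some sequence, or are $O(\sqrt{\text{index}})$.

## 1. Introduction

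Let $X$ be a connected compact Kähler manifold of dimension $n$. Put $V=H^0(X,\Omega^1_X)$, $q=\dim V$ and $p_g=h^{n,0}$. A *pencil of genus $b$* is a holomorphic map with connected fibres onto a curve of genus $b$. Write $\Lambda^{r,s}V=\bigwedge^rV\otimes\bigwedge^s\overline V$, and set
$$c^{r,s}=\operatorname{rank}\big(\Lambda^{r,s}V\to H^{r,s}(X)\big)\le h^{r,s}(X).$$
How small can these ranks be if $X$ is not fibred? This question goes back to Castelnuovo and de Franchis, and is the subject of the paper of Causin and Pirola [CP].

### Previous results

For surfaces with no pencil of genus $\ge2$, the classical bound is $p_g\ge2q-3$. Equality was excluded for $q=5$ by Mendes Lopes, Pardini and Pirola [MPP], and very recently for $q\ge6$ by Du and Ling [DL]. One also has $h^{1,1}\ge3q-2$, which improves to $3q-1$ for odd $q$ [LP] and to $4q-3$ for $q=2^j+1$ [CP, CMP].

For $n$-folds with $q>n$ and no Albanese fibration (higher irrational pencil), the following are known.

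- Catanese [Ca]: $h^{k,0}\ge k(q-k)+1$.
- Causin and Pirola [CP]: the cup product $\phi:\bigwedge^2H^1(X,\mathbb C)\to H^2(X,\mathbb C)$ is injective if $q<2n$. If $q=2n=2^c(2b+1)$, then $\dim\ker\phi\le2c+3$.
- González-Alonso [GA]: $h^{2,0}\ge2(n-1)q-\binom{2n-1}{2}$ if $q\ge2n$.
- Pareschi and Popa [PP]: $\chi(\omega_X)\ge q-n$.

Lazarsfeld and Popa [LP] and Lombardi [Lo] obtain further inequalities under stronger hypotheses. For a non-fibred Kähler group, Amorós and Bauer [AB] show that the number of relations exceeds the number of generators by at least $4q-7$.

To my knowledge, in fixed dimension all previous general lower bounds are of linear order in $q$. We determine the true order of growth.

### New results

**Theorem 1.** *Let $X$ be a smooth projective surface with $q\ge3$ and no pencil of genus $>q/2$. Then*
$$p_g\ge\frac{q^2}{4},\qquad h^{1,1}\ge1+\frac{(q+1)^2}{3}.$$
*Moreover, $p_g=q^2/4$ if and only if $X$ is birational to a product of two curves of genus $q/2$.*

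Since $q^2/4\ge2q-3$ for $q\ge6$, this contains the non-existence theorem of [DL].

The general statement needs no hypothesis on fibrations. For a subspace $W\subset V$, let $\operatorname{rk}W$ be the dimension of its image in $T_x^*X$ at a general point $x$. Thus $a=\operatorname{rk}V$ is the Albanese dimension. Let $P$ be the least concave function on $[0,a]$ such that
$$P(\operatorname{rk}W)\ge\dim W\quad\text{for all }W\subset V.$$
Define the *slopes* of $V$ by $g_i=P(i)-P(i-1)$. Since $\dim W\le q-(a-\operatorname{rk}W)$, we have
$$g_1\ge\dots\ge g_a\ge1,\qquad g_1+\dots+g_a=q.$$
Let $e_k$ denote the $k$-th elementary symmetric polynomial.

**Theorem 2.** *For every compact Kähler manifold with $q>0$, and all $r,s\geq 0$ with $r+s\le a$,*
$$h^{r,s}\ \ge\ c^{r,s}\ \ge\ e_{r+s}(g_1,\dots,g_a).$$

For a product of curves of positive genus, the slopes are the genera. To see this, filter $V$ by the factors: a subspace with $j$ nonzero graded pieces has rank at least $j$. For such products equality holds whenever $s=0$.

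Call $X$ *Albanese semistable* if $q>0$ and $\dim W\le(q/n)\operatorname{rk}W$ for all $W\subset V$. If $q\ge n$ and $X$ has no Albanese fibration, then $\operatorname{rk}W=\min(\dim W,n)$ by [Ca, Theorem 1.14], so $X$ is Albanese semistable.

**Theorem 3.** *Let $X$ be Albanese semistable of dimension $n\ge2$, and put $g=q/n$.*

*(a) For $k=r+s\le n$,*
$$c^{r,s}\ge\binom nk g^k,\qquad c^{1,1}\ge1+\frac{n-1}{n+1}(q+1)^2,\qquad \dim\ker\phi\le\frac{3q(q-n)}{n}.$$

*(b) For $0\le l\le n$, one has $h^{n-l,0}\le\binom nl g^{-l}p_g$.*

*(c) If $q\ge\frac87n^2$, then $\chi(\omega_X)\ge(g-1)^n$.*

In particular, whatever the value of $q$, the kernel studied in [CP] occupies less than a fraction $3/(2n)$ of $\bigwedge^2H^1$.

A product of $n$ curves of genus $g$ gives equality in the bound for $c^{k,0}$, in (b) and in (c). The exponents are optimal even among manifolds with no Albanese fibration. Indeed, the $n$-th symmetric product of a curve of genus $q>n$ has no such fibration, and it has $h^{r,s}=O(q^{r+s})$ and $\chi(\omega_X)=\binom{q-1}{n}$. We do not claim that the constants for $r,s>0$ are optimal. When $q$ is small compared with $n$, the earlier bounds can be better.

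**Theorem 4.** *Let $\Gamma$ be the fundamental group of a compact Kähler manifold, presented with $d$ generators and $R\ge1$ relations. Put $b_1=b_1(\Gamma)$.*

*(a) Suppose that $b_1\ge4$ and that $\Gamma$ does not surject onto a closed orientable surface group of genus $>b_1/4$. Then*
$$b_2(\Gamma)>\tfrac5{24}b_1^2,\qquad R-d>\tfrac5{24}b_1^2-b_1.$$

*(b) Suppose that $\Gamma$ does not surject onto a cocompact Fuchsian group. Then every normal subgroup $\Gamma'$ of finite index $N$ satisfies*
$$b_1(\Gamma')\le\sqrt{5RN}.$$
*The exponent $1/2$ is optimal.*

If $\Gamma$ does surject onto a cocompact Fuchsian group, then $b_1$ grows linearly along the preimages of its torsion-free finite-index normal subgroups. So (b) is a gap theorem for all Kähler groups. Power savings were known in special settings, notably for congruence subgroups of arithmetic lattices [SX].

### The idea

Consider a surface. We choose a Hermitian metric on $V$ that is *balanced*: if $\omega=i\sum\alpha_j\wedge\bar\alpha_j$ for an orthonormal basis, then
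$$\int i\alpha\wedge\bar\alpha\wedge\omega=\frac1q\int\omega^2\quad\text{for every unit }\alpha\in V.$$
At a general point $x$, choose the basis so that $\alpha_3,\dots,\alpha_q$ vanish at $x$. Then $\omega'=i(\alpha_1\wedge\bar\alpha_1+\alpha_2\wedge\bar\alpha_2)$ equals $\omega$ at $x$, while the Hodge index theorem gives $\int\omega'^2\le(4/q^2)\int\omega^2$. So $\alpha_1\wedge\alpha_2$ is large at $x$ and small in $L^2$. This bounds the Bergman kernel of $K_X$ from below, and integration gives $p_g\ge q^2/4$.

The choice of metric follows Kempf and Ness [KN]. Rescaling followed by a trace inequality is also used to bound ranks in combinatorics [BDWY]. Lemma 10 adapts Popovici's use of the Calabi–Yau theorem [Po].

### Standard tools

We use the following two facts.

**Castelnuovo–de Franchis theorem** (see [Ca]). A subspace of $V$ of rank 1 and dimension $\ge2$ is pulled back from a pencil.

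**Khovanskii–Teissier inequality** (see [Gr, DN] for the Kähler case). Let $\omega,\omega',\kappa$ be Kähler forms, let $m\le n$, and put $s_j=\int\omega'^j\wedge\omega^{m-j}\wedge\kappa^{n-m}$. Then $s_j^2\ge s_{j-1}s_{j+1}$. Hence
$$s_k/s_0\le(s_1/s_0)^k\qquad(0\le k\le m).\tag{1}$$
By continuity, (1) also holds for closed semipositive $\omega,\omega'$ with $s_0>0$.

## 2. Balanced metrics

In §§2–3, $V$ may be any nonzero subspace of $H^0(X,\Omega^1_X)$, and $q=\dim V$. Fix a Kähler form $\kappa$ and an integer $m\ge1$ such that
$$\dim W\le\frac qm\operatorname{rk}W\quad\text{for all }W\subset V.\tag{$S_m$}$$
Taking $W=V$ shows that $m\le n$.

Give $V$ a Hermitian metric, with orthonormal basis $\alpha_1,\dots,\alpha_q$. The increasing wedge products $\alpha_I$ with $|I|=k$ form an orthonormal basis of $\bigwedge^kV$. Put
$$\omega=i\sum_j\alpha_j\wedge\bar\alpha_j,\qquad F=\int_X\omega^m\wedge\kappa^{n-m}>0.$$
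The form $\omega$ is closed and semipositive, and it depends only on the metric. For $0\le k\le m$, define a Hermitian form on $\bigwedge^kV$ by
$$\rho_k(\xi,\eta)=\frac{m!}{(m-k)!\,F}\int_Xi^{k^2}\xi\wedge\bar\eta\wedge\omega^{m-k}\wedge\kappa^{n-m}.\tag{2}$$
We use the metric to regard $\rho_k$ as a self-adjoint operator. Since $\sum_{|I|=k}i^{k^2}\alpha_I\wedge\bar\alpha_I=\omega^k/k!$,
$$\operatorname{Tr}\rho_k=\binom mk.\tag{3}$$
Let $\theta$ be the largest eigenvalue of $\rho_1$. By (3), $\theta\ge m/q$.

**Lemma 5.** *There are metrics on $V$ for which $\theta$ is arbitrarily close to $m/q$. If*
$$\min(\operatorname{rk}W,m)>\frac mq\dim W\quad\text{for all }0\ne W\subsetneq V,$$
*then there is a metric with $\rho_1=\frac mq\mathrm{Id}$.*

*Proof.* Let $\Phi:\bigwedge^mV\to H^0(\Omega_X^m)$ be the wedge product. Give its target the norm whose square is $\int i^{m^2}\xi\wedge\bar\xi\wedge\kappa^{n-m}$. Then
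$$F=m!\sum_{|I|=m}\|\Phi(\alpha_I)\|^2.$$
So, as the metric varies with fixed determinant, $F/m!$ runs through the squared norms of the points of the $SL(V)$-orbit of $\Phi$.

Take any basis $\beta_1,\dots,\beta_q$ of $V$ and any integers $w_1\ge\dots\ge w_q$ with sum zero. Put $W_j=\langle\beta_1,\dots,\beta_j\rangle$. Let $I$ consist of the first $m$ indices $j$ with $\operatorname{rk}W_j>\operatorname{rk}W_{j-1}$. Then $\Phi(\beta_I)\ne0$, and $(S_m)$ gives
$$|I\cap\{1,\dots,j\}|=\min(\operatorname{rk}W_j,m)\ge mj/q.$$
Summation by parts yields
$$\sum_{i\in I}w_i=\sum_{j<q}(w_j-w_{j+1})\,|I\cap\{1,\dots,j\}|+mw_q\ \ge\ \frac mq\sum_jw_j=0.\tag{4}$$
Thus no one-parameter subgroup of $SL(V)$ drives $\Phi$ to $0$. By the Hilbert–Mumford criterion [MFK, Ch. 2], $0$ is not in the orbit closure of $\Phi$. Hence $\log F$ is bounded below on the space $SL(q,\mathbb C)/SU(q)$ of metrics with fixed determinant.

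This space is a complete Riemannian manifold. A smooth function bounded below on such a manifold has points with arbitrarily small gradient: otherwise it would tend to $-\infty$ along its unit-speed descending gradient flow.

Replace an orthonormal basis $\alpha_j$ by $e^{t\lambda_j}\alpha_j$, where the $\lambda_j$ are real with sum zero. The derivative of $\log F$ at $t=0$ is $2\sum_j\lambda_j\rho_1(\alpha_j,\alpha_j)$. So the norm of the gradient is a fixed multiple of the Hilbert–Schmidt norm of $\rho_1-\frac mq\mathrm{Id}$. This proves the first assertion.

Under the strict hypothesis, (4) is strict whenever $w\ne0$. The Hilbert–Mumford criterion then shows that $\Phi$ is stable, so its orbit is closed. Hence $F$ attains its minimum, and the gradient vanishes there. ∎

## 3. The main estimate

Fix any metric on $V$. For an $m$-dimensional subspace $E\subset V$, let $P_E^{(k)}$ be the orthogonal projection of $\bigwedge^kV$ onto $\bigwedge^kE$. Put $\omega_E=i\sum_{j=1}^mu_j\wedge\bar u_j$, where $(u_j)$ is an orthonormal basis of $E$.

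The first lemma is global.

**Lemma 6.** *For every such $E$ and every $0\le k\le m$,*
$$\operatorname{Tr}\big(\rho_kP_E^{(k)}\big)\le\binom mk\theta^k.$$

*Proof.* Put $s_j=\int\omega_E^j\wedge\omega^{m-j}\wedge\kappa^{n-m}$. The computation that gave (3) gives
$$\operatorname{Tr}\big(\rho_kP_E^{(k)}\big)=\binom mk\frac{s_k}{s_0}.\tag{5}$$
For $k=1$ the left side is at most $m\theta$, so $s_1/s_0\le\theta$. Now apply (1). ∎

The second lemma is pointwise.

**Lemma 7.** *The operator $\rho_k$ is a convex combination of the projections $P_E^{(k)}$.*

*Proof.* Fix $x\in X$ and take the singular value decomposition of the evaluation map $V\to T_x^*X$. It gives an orthonormal basis $(\alpha_j)$ of $V$ and a coframe with $\kappa(x)=i\sum dz_j\wedge d\bar z_j$, such that
$$\alpha_j(x)=\sqrt{\lambda_j}\,dz_j\quad(j\le t),\qquad \alpha_j(x)=0\quad(j>t),$$
where $\lambda_j>0$ for $j\le t$. Put $\lambda_j=0$ for $j>t$, and $\lambda_S=\prod_{j\in S}\lambda_j$. For $|I|=|J|=k$, we have at $x$
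$$i^{k^2}\alpha_I\wedge\bar\alpha_J\wedge\omega^{m-k}\wedge\kappa^{n-m}
=\delta_{IJ}\,(m-k)!\,(n-m)!\sum_{S\supset I,\ |S|=m}\lambda_S\,\frac{\kappa^n}{n!}.$$
So the integrand of (2) at $x$ is a positive multiple of $\sum_{|S|=m}\lambda_SP^{(k)}_{E_S}$, where $E_S=\langle\alpha_j:j\in S\rangle$.

The projections $P_E^{(k)}$ form a compact set and all have trace $\binom mk$. The convex cone they generate is therefore closed, so it contains the integral $\rho_k$. By (3), the coefficients sum to 1. ∎

Write $\rho_k=\sum_\nu t_\nu P^{(k)}_{E_\nu}$ as in Lemma 7. Applying Lemma 6 to each term gives the main estimate:
$$\operatorname{Tr}\rho_k^2=\sum_\nu t_\nu\operatorname{Tr}\big(\rho_kP^{(k)}_{E_\nu}\big)\le\binom mk\theta^k.\tag{6}$$

When $\operatorname{rk}V=n$, let $N^{r,s}(X,V)$ be the rank of the pairing
$$\Lambda^{r,s}V\times\Lambda^{n-r,n-s}V\to\mathbb C,\qquad(\xi,\xi^*)\mapsto\int_X\xi\wedge\xi^*.$$
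It is at most $c^{r,s}$, and it is unchanged by modifications of $X$.

**Proposition 8.** *Assume $(S_m)$, and let $k=r+s\le m$. Then*
$$c^{r,s}\ge\binom mk\Big(\frac qm\Big)^k.$$
*If $m=n$, the same bound holds for $N^{r,s}(X,V)$. If $m\ge2$, then also*
$$c^{1,1}\ge1+\frac{m-1}{m+1}(q+1)^2.$$

*Proof.* Define a Hermitian form $Q$ on $\Lambda^{r,s}V$ by
$$Q(\xi\otimes\bar\eta,\ \xi'\otimes\bar\eta')=\rho_k(\xi\wedge\eta',\ \xi'\wedge\eta).$$
Up to a constant factor, this is the integral of $\xi\wedge\bar\eta$ against the closed form $\bar\xi'\wedge\eta'\wedge\omega^{m-k}\wedge\kappa^{n-m}$. Hence $\operatorname{rank}Q\le c^{r,s}$. When $m=n$, we also get $\operatorname{rank}Q\le N^{r,s}(X,V)$.

Use the orthonormal basis $\alpha_I\otimes\bar\alpha_J$. A $k$-element set splits into an $r$-element set and an $s$-element set in $\binom kr$ ways. Therefore
$$\operatorname{Tr}Q=\sum_{I,J}\rho_k(\alpha_I\wedge\alpha_J,\alpha_I\wedge\alpha_J)=\binom kr\operatorname{Tr}\rho_k,$$
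$$\operatorname{Tr}Q^2=\sum_{I,J,I',J'}\big|\rho_k(\alpha_I\wedge\alpha_{J'},\alpha_{I'}\wedge\alpha_J)\big|^2=\binom kr^2\operatorname{Tr}\rho_k^2.$$
Apply Cauchy–Schwarz to the nonzero eigenvalues of $Q$, and use (3) and (6):
$$\operatorname{rank}Q\ge\frac{(\operatorname{Tr}Q)^2}{\operatorname{Tr}Q^2}\ge\binom mk\theta^{-k}.$$
By Lemma 5 we may let $\theta\to m/q$. This proves the first two assertions.

Now take $r=s=1$ and put $\tau=m(m-1)$. Then $\operatorname{Tr}Q=\tau$ and $\operatorname{Tr}Q^2\le2\tau\theta^2$. The unit vector $v=q^{-1/2}\sum_j\alpha_j\otimes\bar\alpha_j$ satisfies
$$Q(v,v)=\frac1q\sum_{j,l}\rho_2(\alpha_j\wedge\alpha_l,\alpha_l\wedge\alpha_j)=-\frac\tau q.$$
So $Q$ has an eigenvalue $\le-\tau/q$. The remaining eigenvalues have sum at least $\tau(1+1/q)$, and the sum of their squares is at most $2\tau\theta^2-\tau^2/q^2$. Hence
$$\tau^2(1+1/q)^2\le(c^{1,1}-1)\big(2\tau\theta^2-\tau^2/q^2\big).$$
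Letting $\theta\to m/q$ gives
$$c^{1,1}-1\ge\frac{\tau(q+1)^2}{2m^2-\tau}=\frac{m-1}{m+1}(q+1)^2.\qquad∎$$

**Proof of Theorem 3(a).** The first two bounds are Proposition 8 with $m=n$. They give
$$\dim\ker\phi=q(2q-1)-2c^{2,0}-c^{1,1}\le(q-n)\Big(\frac qn+\frac{2(q+1)}{n+1}\Big)\le\frac{3q(q-n)}n,$$
where the last step uses $q\ge n$. ∎

## 4. Proof of Theorem 2

We first show that unequal slopes produce a fibration. The lemma is a variant of the generalized Castelnuovo–de Franchis theorem of [Ca].

**Lemma 9.** *Let $W\subset H^0(X,\Omega_X^1)$ have rank $t\ge1$ and dimension $gt$, with $g>1$. Suppose that $\dim W'\le g\operatorname{rk}W'$ for all $W'\subset W$. Then, after replacing $X$ by a Kähler modification, there is a surjective holomorphic map $f:X\to Y$ with connected fibres onto a smooth projective $t$-fold such that $W\subset f^*H^0(Y,\Omega_Y^1)$.*

*Proof.* Consider the meromorphic map from $X$ to a Grassmannian given by
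$$x\mapsto W_x=\{\alpha\in W:\alpha(x)=0\}.$$
Resolve it, take the Stein factorization, and resolve again. This gives $f:X\to Y$ with connected fibres and $Y$ smooth and projective.

Near a general point, choose coordinates such that $dz_1,\dots,dz_t\in W$. Every $\alpha\in W$ has the form $\sum_{j\le t}h_j\,dz_j$. Since $d\alpha=0$, the $h_j$ depend only on $z_1,\dots,z_t$. The same is then true of $W_x$, so $\dim Y\le t$.

Let $W'\subset W$ consist of the forms that restrict to zero on a smooth fibre $Z$. It is the kernel of $W\to H^1(Z,\mathbb C)$, so it does not depend on $Z$. Clearly $\operatorname{rk}W'\le\dim Y$. For general $x$ we have $W_x\subset W'$, because $W_x$ is generically constant on the fibre through $x$. It follows that $\dim W-\dim W'=t-\operatorname{rk}W'$, and so
$$gt\le g\operatorname{rk}W'+t-\operatorname{rk}W'.$$
As $g>1$, this forces $\operatorname{rk}W'=t$. Thus $W'=W$ and $\dim Y=t$.

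Over the smooth locus of $f$, each $\alpha\in W$ is therefore the pull-back of a holomorphic form $\beta$. The current $f_*(\alpha\wedge\kappa^{n-t})/\int_Z\kappa^{n-t}$ is $\bar\partial$-closed of type $(1,0)$. It is thus a holomorphic form on $Y$, and it extends $\beta$. ∎

The definition of the slopes applies to any subspace of $H^0(X,\Omega^1_X)$.

**Claim.** *If $V\subset H^0(X,\Omega^1_X)$ has rank $n=\dim X$ and slopes $g_1,\dots,g_n$, then $N^{r,s}(X,V)\ge e_k(g_1,\dots,g_n)$ for $k=r+s\le n$.*

*Proof.* We use induction on $n$. If all slopes are equal, then $(S_n)$ holds and Proposition 8 applies.

Otherwise, let $t<n$ be the multiplicity of $g_1$. Then $g_1>1$, and $(t,tg_1)$ is a vertex of the graph of $P$. So there is a subspace $W\subset V$ of rank $t$ and dimension $tg_1$. It satisfies the hypothesis of Lemma 9. Let $f:X\to Y$ be the resulting fibration and let $Z$ be a smooth fibre.

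For every subspace $U$ with $W\subset U\subset V$, we have
$$\operatorname{rk}(U|_Z)=\operatorname{rk}U-t.$$
This holds for general $Z$, since $W$ generically spans $f^*\Omega_Y^1$. It then holds for every smooth $Z$, since the left side is the largest $j$ for which $\bigwedge^jU\to H^j(Z,\mathbb C)$ is nonzero.

In particular, the kernel of $V\to V|_Z$ has rank $t$. Its dimension is therefore at most $P(t)=\dim W$, so it equals $W$. Thus $V|_Z\cong V/W$ has rank $n-t$, and its concave function is bounded above by $j\mapsto P(t+j)-P(t)$, with the same endpoints. In other words, its slopes are majorized by $(g_{t+1},\dots,g_n)$.

Elementary symmetric polynomials are Schur-concave on the positive orthant [MO, §3.F]. Induction therefore gives
$$N^{r_1,s_1}(Y,W)\ge e_{r_1+s_1}(g_1,\dots,g_t),\qquad N^{r_2,s_2}(Z,V|_Z)\ge e_{r_2+s_2}(g_{t+1},\dots,g_n).$$

For each $j$ with $0\le j\le t$ and $0\le k-j\le n-t$, fix one splitting $(r,s)=(r_1,s_1)+(r_2,s_2)$ into nonnegative integers with $r_1+s_1=j$. Choose families of the largest possible size
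$$\eta_{j\mu}\in\Lambda^{r_1,s_1}W,\qquad \psi_{j\nu}\in\Lambda^{r_2,s_2}V,$$
together with elements $\eta^*_{j\mu}\in\Lambda^{t-r_1,t-s_1}W$ and $\psi^*_{j\nu}\in\Lambda^{n-t-r_2,n-t-s_2}V$, such that
$$\int_Y\eta_{j\mu}\wedge\eta^*_{j\mu'}=\delta_{\mu\mu'},\qquad\int_Z\psi_{j\nu}\wedge\psi^*_{j\nu'}=\delta_{\nu\nu'}.$$
Consider the square matrix with entries
$$\int_X(\eta_{j\mu}\wedge\psi_{j\nu})\wedge(\eta^*_{j'\mu'}\wedge\psi^*_{j'\nu'}).$$
If $j>j'$, the entry vanishes, because $\eta_{j\mu}\wedge\eta^*_{j'\mu'}$ comes from $Y$ and has degree $>2t$. If $j=j'$, integration along the fibres shows that the entry is $\pm\delta_{\mu\mu'}\delta_{\nu\nu'}$. The matrix is therefore invertible, and
$$N^{r,s}(X,V)\ge\sum_je_j(g_1,\dots,g_t)\,e_{k-j}(g_{t+1},\dots,g_n)=e_k(g_1,\dots,g_n).\qquad∎$$

To prove Theorem 2, let $X_0$ be a Kähler resolution of the Albanese image of $X$. Modify $X$ so that it maps holomorphically onto $X_0$. Then $V=H^0(X,\Omega_X^1)$ is pulled back from $X_0$, and it has the same slopes there. For $\xi\in\Lambda^{r,s}V$ and $\xi^*\in\Lambda^{a-r,a-s}V$,
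$$\int_X\xi\wedge\xi^*\wedge\kappa^{n-a}=C\int_{X_0}\xi\wedge\xi^*,$$
where $C>0$ is the integral of $\kappa^{n-a}$ over a general fibre. Hence $c^{r,s}\ge N^{r,s}(X_0,V)$, and the Claim applies. ∎

## 5. The Euler characteristic

Let $X$ be Albanese semistable. Take $V=H^0(X,\Omega_X^1)$ and $m=n$, and fix a metric on $V$. Let $X^\circ$ be the Zariski open set on which $V$ generates $\Omega^1_X$. There $\omega$ is a Kähler form.

Let $\mu$ be the probability measure $\omega^n/\int\omega^n$. For any holomorphic $k$-form $\varphi$, put
$$\|\varphi\|^2=\int_{X^\circ}|\varphi|_\omega^2\,d\mu=\frac{n!}{(n-k)!\int\omega^n}\int_Xi^{k^2}\varphi\wedge\bar\varphi\wedge\omega^{n-k}.$$
On $\bigwedge^kV$ this agrees with $\rho_k$.

**Lemma 10.** *If $\varphi$ and $\psi$ are holomorphic forms whose degrees add up to $n$, then $\|\varphi\wedge\psi\|\le\|\varphi\|\,\|\psi\|$.*

*Proof.* The norms depend only on the class of $\omega$, and they do so continuously. Replacing $\omega$ by $\omega+\varepsilon\kappa$, we may assume that $\omega$ is Kähler on $X$.

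Put $\sigma=\varphi\wedge\psi$ and fix $\delta>0$. By Yau's theorem [Y], there is a Kähler form $\omega'$ in the same class whose normalized volume is
$$d\mu'=\frac{|\sigma|_\omega^2+\delta}{\|\sigma\|^2+\delta}\,d\mu.$$
Since $\sigma$ has top degree, $|\sigma|^2_{\omega'}d\mu'=|\sigma|^2_\omega d\mu$. Since the degrees of $\varphi$ and $\psi$ are complementary, $|\sigma|_{\omega'}\le|\varphi|_{\omega'}|\psi|_{\omega'}$ pointwise. Hence
$$\|\varphi\|\,\|\psi\|\ge\int|\sigma|_{\omega'}\,d\mu'
=\int|\sigma|_\omega\sqrt{\frac{|\sigma|_\omega^2+\delta}{\|\sigma\|^2+\delta}}\,d\mu
\ge\frac{\|\sigma\|^2}{\sqrt{\|\sigma\|^2+\delta}}.$$
Let $\delta\to0$. ∎

For $x\in X^\circ$, let $K_x\subset V$ be the space of forms vanishing at $x$, and let $E_x=K_x^\perp$. An orthonormal basis $\alpha_1,\dots,\alpha_n$ of $E_x$ gives an $\omega$-orthonormal coframe at $x$.

**Proof of Theorem 3(b).** Put $B_k(x)=\sum_j|\varphi_j(x)|^2_\omega$, where $(\varphi_j)$ is an orthonormal basis of $H^0(\Omega_X^k)$. Then $\int B_k\,d\mu=h^{k,0}$. Moreover, $B_n(x)$ is the squared norm of evaluation at $x$ on $H^0(\Omega^n_X)$.

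Fix $x\in X^\circ$, an orthonormal basis $\alpha_1,\dots,\alpha_n$ of $E_x$, and $J\subset\{1,\dots,n\}$ with $|J|=l$. By Lemma 10, the functional $\varphi\mapsto(\alpha_J\wedge\varphi)(x)$ on $H^0(\Omega_X^{n-l})$ has squared norm at most $\|\alpha_J\|^2B_n(x)$. That is,
$$\sum_j|(\alpha_J\wedge\varphi_j)(x)|_\omega^2\le\|\alpha_J\|^2B_n(x).$$
Sum over $J$ and use Lemma 6:
$$B_{n-l}(x)\le\operatorname{Tr}\big(\rho_lP^{(l)}_{E_x}\big)B_n(x)\le\binom nl\theta^lB_n(x).$$
Now integrate, and let $\theta\to1/g$. ∎

**Proof of Theorem 3(c).** Write $h^{n-l,0}=\binom nl g^{n-l}(1+\varepsilon_l)$. Parts (a) and (b) say that $0\le\varepsilon_l\le\varepsilon_0$. Therefore
$$\begin{aligned}
\chi(\omega_X)=\sum_l(-1)^lh^{n-l,0}
&\ge(g-1)^n+g^n\varepsilon_0\Big(1-\sum_{l\text{ odd}}\binom nl g^{-l}\Big)\\
&\ge(g-1)^n+g^n\varepsilon_0\big(1-\sinh(n/g)\big).
\end{aligned}$$
The hypothesis gives $n/g\le7/8$, and $\sinh(7/8)<1$. ∎

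## 6. Proof of Theorem 1

By the Castelnuovo–de Franchis theorem, the hypothesis implies $(S_2)$. Proposition 8 then gives both inequalities. A product of two curves of genus $q/2$ has $p_g=q^2/4$.

Conversely, suppose that $p_g=q^2/4$. Then $q=2b$ with $b\ge2$.

Suppose first that $X$ has a pencil of genus $b$, with fibre genus $h$. Then $q\le b+h$, so $h\ge b\ge2$. By Beauville [Be], $\chi(\mathcal O_X)\ge(b-1)(h-1)$, and $q=b+h$ holds only if $X$ is birational to the product of the base and a fibre. Here $\chi(\mathcal O_X)=(b-1)^2$. So $h=b$, and $X$ is birational to a product as claimed.

Now suppose that all pencils have genus $<q/2$. We derive a contradiction.

Blow up $X$ so that $x\mapsto K_x$ extends to a morphism to the Grassmannian. By Lemma 5, we can choose the metric so that $\rho_1=\frac2q\mathrm{Id}$. Write $P_x=P_{E_x}^{(1)}$. For $m=n=2$, the computation in Lemma 7 reads
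$$\rho_k=\int_{X^\circ}P^{(k)}_{E_x}\,d\mu(x).\tag{7}$$

*Step 1: $[\omega_{E_x}]=\frac2q[\omega]$ for all $x\in X^\circ$.*

By (5), (7) and Lemma 6,
$$\frac4{q^2}=\frac1{p_g}\le\operatorname{Tr}\rho_2^2=\int_{X^\circ}\frac{[\omega_{E_x}]^2}{[\omega]^2}\,d\mu(x),\qquad\frac{[\omega_{E_x}]^2}{[\omega]^2}\le\frac4{q^2}.$$
So the last inequality is an equality for every $x\in X^\circ$. Also $[\omega_{E_x}]\cdot[\omega]=\frac2q[\omega]^2$ by (5). The class $[\omega_{E_x}]-\frac2q[\omega]$ is thus orthogonal to $[\omega]$ and has square zero. It vanishes by the Hodge index theorem.

*Step 2: polarization.*

Define a linear map $c:\operatorname{End}V\to H^{1,1}(X)$ by sending the endomorphism $w\mapsto\langle w,v\rangle u$ to $[iu\wedge\bar v]$. Then $c(P_x)=[\omega_{E_x}]$.

When $E_x\cap K_y=0$, let $P(x,y)$ be the projection onto $E_x$ along $K_y$. It is antiholomorphic in $x$ and holomorphic in $y$. Its domain is the complement of a proper analytic subset of $\overline X\times X$, so it is connected. The diagonal is totally real of maximal dimension, and $P(x,x)=P_x$. Step 1 and the identity theorem give
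$$c(P(x,y))=\tfrac2q[\omega]\tag{8}$$
on the whole domain.

*Step 3: for each $x\in X^\circ$, some nonzero $u\in E_x$ is pulled back from a pencil of genus $\ge2$.*

Let $\mathcal Q$ be the rank 2 bundle with fibres $V/K_y$, and let $\pi_y:V\to\mathcal Q_y$ be the quotient map. Put $M(y)=\pi_y|_{E_x}$.

The map $y\mapsto K_y$ is nonconstant, since $q>2$. So $\det\mathcal Q$ is globally generated and nontrivial. The section $\det M$ is nonzero at $x$, and its divisor $\Delta$ is therefore nonzero, effective and nef.

If $M$ vanished at every point of $\Delta$, so would all forms in $E_x$. We would then have $[\omega_{E_x}]\cdot\Delta=0$. This contradicts the Hodge index theorem, since $[\omega_{E_x}]^2>0$, $\Delta^2\ge0$ and $[\Delta]\ne0$. Hence $M(y_0)$ has rank exactly 1 at some point $y_0$.

In a local frame of $\mathcal Q$ near $y_0$,
$$\det M(y)\cdot P(x,y)=\operatorname{adj}M(y)\circ\pi_y.$$
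Multiply (8) by $\det M(y)$ and let $y\to y_0$. We find that $c$ kills a rank one endomorphism with image in $E_x$. So $[u\wedge\bar v]=0$ for some nonzero $u\in E_x$ and $v\in V$.

It follows that $\int u\wedge v\wedge\bar u\wedge\bar v=0$, and so $u\wedge v=0$. The forms $u$ and $v$ are independent, because $[iu\wedge\bar u]\ne0$. The Castelnuovo–de Franchis theorem now provides the pencil.

*Step 4: conclusion.*

Let $W\ni u$ be the space of all holomorphic 1-forms pulled back from this pencil. Since $\operatorname{rk}W=1$ and $u(x)\ne0$, we have an orthogonal decomposition $W=\mathbb Cu\oplus(W\cap K_x)$. Hence $\operatorname{Tr}(P_xP_W)=1$, where $P_W$ is the orthogonal projection onto $W$.

Only countably many subspaces $W$ arise from pencils, because $W\oplus\overline W$ is defined over $\mathbb Q$. So for one of them, the real-analytic function $x\mapsto\operatorname{Tr}(P_xP_W)$ equals 1 on a set of positive measure. It then equals 1 on all of $X^\circ$. By (7),
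$$1=\operatorname{Tr}(\rho_1P_W)=\tfrac2q\dim W.$$
Thus the pencil has genus $q/2$, a contradiction. ∎

## 7. Proof of Theorem 4

Write $\Gamma=\pi_1(X)$.

**(a)** We have $q=b_1/2\ge2$. A pencil induces a surjection on fundamental groups, so $X$ has no pencil of genus $>q/2$. Hence $(S_2)$ holds. Proposition 8 with $m=2$ gives
$$\operatorname{rank}\phi\ge\frac{q^2}2+1+\frac{(q+1)^2}3>\frac5{24}b_1^2.$$
The map $\phi$ factors through $H^2(\Gamma,\mathbb C)$, so $b_2(\Gamma)>\frac5{24}b_1^2$.

The presentation complex $L$ satisfies $b_2(L)\ge b_2(\Gamma)$ and $R-d=b_2(L)-b_1$. This gives the second inequality.

**(b)** Let $X'\to X$ be the Galois cover corresponding to $\Gamma'$, with group $G$ and irregularity $q'$. We may assume $q'\ge2$. The corresponding cover of $L$ has $RN$ two-cells, so $b_2(\Gamma')\le RN$. If $X'$ has no pencil of genus $>q'/2$, the proof of (a) gives
$$b_1(\Gamma')^2<\tfrac{24}5RN,$$
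as required.

Suppose instead that $f:X'\to B$ is a pencil of genus $>q'/2$. Then $B$ has genus at least 2. Put $W=f^*H^0(\Omega_B^1)$. For each $\sigma\in G$, a dimension count gives $W\cap\sigma^*W\ne0$. So $f$ and $f\circ\sigma$ define the same foliation, and they have the same general fibres. Thus $G$ acts on $B$, and $f$ is equivariant.

Lift $f$ to a map $\tilde f$ from the universal cover of $X$ to the upper half-plane. For each $\gamma\in\Gamma$ there is a unique $\lambda(\gamma)\in PSL_2(\mathbb R)$ with $\tilde f\circ\gamma=\lambda(\gamma)\circ\tilde f$. The map $\lambda$ is a homomorphism, and its image contains $\lambda(\Gamma')=\pi_1(B)$ with finite index. The image is therefore a cocompact Fuchsian group, contrary to the hypothesis.

**Optimality.** Let $C$ be a curve of genus 2, let $\pi=\pi_1(C)$, and let $\Gamma=(\pi\times\pi)\rtimes\mathbb Z/2$, where the involution exchanges the factors. This group is Kähler. It is the fundamental group of $(C\times C\times S)/(\mathbb Z/2)$, where $S$ is a K3 surface with a free involution.

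Under any homomorphism $\Gamma\to PSL_2(\mathbb R)$, the images of the two factors are conjugate and commute with each other. Centralizers of nontrivial elements of $PSL_2(\mathbb R)$ are abelian, so the image of $\Gamma$ is virtually abelian. Thus $\Gamma$ satisfies the hypothesis of (b).

If $\pi'\subset\pi$ is normal of index $j$, then $\pi'\times\pi'$ is normal in $\Gamma$ of index $N=2j^2$. Its first Betti number is $4(j+1)>\sqrt{8N}$. ∎
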